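\documentclass[12pt]{article}
\usepackage{amssymb, latexsym, amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newenvironment{proof}{\noindent {\em Proof.}}{\hfill $\Box$\medskip}
\numberwithin{thm}{section} \numberwithin{cor}{section}
\numberwithin{pro}{section} \numberwithin{lem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\m}{\mathfrak m}
\newcommand{\D}{\mathcal D}
\newcommand{\ep}{\epsilon}

\begin{document}
\title{Quasilocal mass in higher dimensions and Ricci-flat fill-ins}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In spacetime dimension five or more, a generic surface of codimension two has no flat reference, and its Brown-York and Wang-Yau masses are undefined. We use a Ricci-flat reference instead. For every metric near that of a strictly convex hypersurface in $\R^n$, we prove that a Ricci-flat ball is the unique maximizer of total mean curvature among all mean convex fill-ins of nonnegative scalar curvature (taken to be spin if $n\geq 8$). The resulting quasilocal energy is nonnegative for admissible observers, and its limit at spatial infinity is the ADM energy-momentum.
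\end{abstract}

\section{Review of quasilocal energy and its reference term}

Wang and Yau \cite{wy1,wy2} assign an energy to a spacelike 2-sphere and an observer, and prove that it is nonnegative. In \cite{wy3} they show that on large spheres it converges to the ADM energy-momentum. Like that of Brown and York \cite{by}, their construction rests on Weyl's embedding theorem, and so it is tied to four spacetime dimensions. In this article we construct the energy in all higher dimensions, on an open set of surfaces containing the large coordinate spheres. We prove its positivity and compute its limit.

We begin with the definition. Let $(M^n,g,p)$ be an initial data set, with $p(X,X')=\langle\nabla_Xe_0,X'\rangle$ for the future unit normal $e_0$. Let $\Sigma\subset M$ be a sphere with induced metric $\sigma$, outward normal $\nu$ and mean curvature $H>|\tr_\Sigma p|$. For functions $\tau$ and $\theta$ on $\Sigma$, set
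\begin{equation}\label{gmc}
\mathcal H_\theta=\sqrt{1+|\nabla\tau|^2}\,(H\cosh\theta+\tr_\Sigma p\,\sinh\theta)+p(\nabla\tau,\nu)+\nabla\tau\cdot\nabla\theta .
\end{equation}
Here $\tau$ is the time function of the observer and $\theta$ is the boost angle of a normal frame. The integral of $\mathcal H_\theta$ is strictly convex in $\theta$, and its minimizer is the canonical gauge. The quasilocal energy is
\begin{equation}\label{qle}
E(\Sigma,\tau)=\frac{1}{(n-1)\omega_{n-1}}\Big[\Lambda(\sigma+d\tau^2)-\min_\theta\int_\Sigma\mathcal H_\theta\,dv_\sigma\Big],
\end{equation}
where $\omega_{n-1}=|S^{n-1}|$. For $n=3$, the reference term $\Lambda(\hat\sigma)$ is the total mean curvature of the convex isometric embedding of $\hat\sigma$ into $\R^3$. The Brown-York mass is the case $p=0$, $\tau=0$.

For $n\geq4$ the embedding problem is overdetermined. The positivity theorems of Shi and Tam \cite{st}, Eichmair, Miao and Wang \cite{emw} and Chow \cite{chow} assume that an embedding exists, which excludes a generic metric. You \cite{you} defines a reference for $n=4$ from the contracted Gauss equation and studies it at infinity. Mantoulidis and Miao \cite{mm} take as reference the supremum of the total mean curvature over mean convex fill-ins with nonnegative scalar curvature, and ask for a characterization of the maximizers. The supremum is finite \cite{sww,bar,fhh}, and the critical points among scalar-flat metrics are the Ricci-flat ones \cite{mst}. To our knowledge, its value has not been determined on any open set of boundary metrics when $n\geq4$.

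From now on $n\geq4$. Let $\Omega\subset\R^n$ be a bounded smooth domain whose boundary $\Sigma$ has positive definite second fundamental form, and let $\delta$ be the Euclidean metric. A {\em fill-in} of $(\Sigma,\sigma)$ is a compact connected orientable Riemannian manifold whose entire boundary is identified isometrically with $(\Sigma,\sigma)$. If $n\geq8$ we take it to be spin. This is used only to apply the positive mass theorem \cite{sy1,sch,wi}: a complete scalar-flat manifold with one asymptotically flat end, of order greater than $(n-2)/2$, has nonnegative mass. The proofs of that theorem in all dimensions \cite{sy3,bw} therefore remove the spin assumption.

\begin{thm}\label{main}
There is $\ep_0=\ep_0(\Omega)>0$ with the following property. Let $g_0$ be a smooth Ricci-flat metric on $\bar\Omega$ with $\|g_0-\delta\|_{C^7}\leq\ep_0$, boundary metric $\sigma$ and boundary mean curvature $H_0$. Let $(M,g)$ be a fill-in of $(\Sigma,\sigma)$ with a smooth vector field $Y$ such that
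\[R_g\geq2|Y|^2-2\dv Y\ \text{ on }M,\qquad H_Y:=H-\langle Y,\nu\rangle>0\ \text{ on }\Sigma.\]
Then
\[\int_\Sigma H_Y\,dv_\sigma\leq\int_\Sigma H_0\,dv_\sigma,\]
and equality implies that $(M,g)$ is isometric to $(\bar\Omega,g_0)$.
\end{thm}

In \S2 we show that every $\sigma$ which is $C^9$-close to the Euclidean boundary metric bounds such a $g_0$. Let $\mathcal U$ be the set of metrics on $S^{n-1}$ isometric to one of these, for some $\Omega$. For $\sigma\in\mathcal U$ we {\em define} $\Lambda(\sigma)=\int_\Sigma H_0\,dv_\sigma$. Taking $Y=0$ gives the following, which also shows that $\Lambda$ is independent of all choices.

\begin{cor}\label{by}
Let $\sigma\in\mathcal U$. Every fill-in of $\sigma$ with $R\geq0$ and $H>0$ satisfies $\int H\,dv_\sigma\leq\Lambda(\sigma)$. Up to isometry, exactly one such fill-in attains equality, and it is a Ricci-flat ball.
\end{cor}

Thus the Brown-York mass is defined, nonnegative and rigid on an open set of boundary metrics in every dimension. The spacetime statements are in \S5.

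The smallness assumption in Theorem \ref{main} concerns only the reference, and $\ep_0$ is not explicit. No bound is placed on the geometry or topology of $M$, or on the size of $H$. This separates the theorem from local rigidity results such as \cite{mt,qy}, which treat nearby metrics and compare mean curvatures pointwise. See \cite{zz} for rigidity of small spherical caps among arbitrary fill-ins.

The reference need not have a parallel spinor, so Witten's argument does not apply directly. Instead we choose a map $f$ from an asymptotically flat extension of $M$ to $\R^n$ which is almost isometric off an exceptional set, and we subtract $f^*(g_0-\delta)$ from the metric. The positive mass theorem for the new metric produces a better map $f$, and this procedure is a contraction. The construction of the map in \S3, by minimal graphs and conformal factors, is due to G. Wang and Y. Zhang \cite{wz}, who used it to extend the stability theorem of Dong and Song \cite{ds} to all dimensions.

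\section{Existence of the Ricci-flat reference}

The Dirichlet problem for Einstein metrics loses a derivative. It is otherwise well behaved when $H\sigma-A$ is definite, where $A$ is the second fundamental form; see Anderson \cite{an}, Witten \cite{wi2} and the introduction of \cite{aa}. We prove the version that we need. Let $\sigma_*$ be the metric induced on $\Sigma$ by $\delta$.

\begin{pro}\label{exist}
On a $C^{8,1/2}$ neighborhood of $\sigma_*$ there is a smooth map $\sigma\mapsto g_\sigma\in C^{7,1/2}(\bar\Omega)$, with $g_{\sigma_*}=\delta$, such that $g_\sigma$ is Ricci-flat and induces $\sigma$. If $\sigma$ is smooth, so is $g_\sigma$. The total mean curvature $\Lambda(\sigma)$ of $g_\sigma$ has derivative
\begin{equation}\label{dLambda}
\Lambda'(\sigma)b=\frac12\int_\Sigma\langle H\sigma-A,b\rangle\,dv_\sigma .
\end{equation}
\end{pro}

\begin{proof}
Write $g^\top$ for the induced metric. Put $W^k=g^{ij}\Gamma_{ij}^k$ and $e^{2w}=\tr_{\sigma_*}g^\top/\tr_{\sigma_*}\sigma$. Consider
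\begin{equation}\label{bvp}\begin{split}
&\Ric_g-\tfrac12\mathcal L_Wg=0\quad\text{in }\Omega,\\
&W=0,\qquad g^\top-e^{2w}\sigma=0,\qquad H^2-|A|^2=e^{-4w}R_\sigma\quad\text{on }\Sigma .
\end{split}\end{equation}
The second boundary expression is trace-free with respect to $\sigma_*$, so there are $n(n+1)/2$ boundary conditions. For a solution, the Bianchi identity gives $\Delta W+\Ric(W)=0$. Hence $W=0$ if $g$ is near $\delta$. The Gauss equation then reads
\[2(n-2)\Delta_\sigma w+(n-2)(n-3)|\nabla w|^2=R_\sigma(1-e^{-2w}).\]
Since $R_\sigma>0$, the maximum principle gives $w=0$. By the implicit function theorem and elliptic regularity, it suffices to show that the linearization of (\ref{bvp}) at $(\delta,\sigma_*)$ is elliptic and invertible.

The interior operator is $-\frac12\Delta$. Freeze the coefficients at a boundary point, with outward coordinate $t\leq0$. Consider a solution $be^{i\xi\cdot x+st}$ of $(\Delta-\lambda)(\cdot)=0$, where $\lambda\geq0$ and $s=(|\xi|^2+\lambda)^{1/2}>0$. The second boundary condition gives $b_{ac}=\phi\delta_{ac}$ for tangential indices. Put $z=(\frac12\tr b-\phi)/s$. The first condition gives
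\[b_{an}=i\xi_az,\qquad\lambda z=(n-2)s\phi .\]
With $\pi=H\sigma_*-A>0$, the third gives $s\phi\tr\pi+2\pi(\xi,\xi)z=0$. Hence $z=\phi=0$ and $b=0$. The problem is thus elliptic with parameter. It is invertible for large $\lambda$ \cite{av}, and so has index zero.

Let $b$ be in the kernel, and denote variations by a prime. The linearized forms of the two arguments above give $W'=0$, $\Ric'=0$ and $b^\top=0$. The Gauss equation gives $\langle\pi,A'\rangle=0$. We claim that every variation of $\delta$ with $b^\top=0$ satisfies
\begin{equation}\label{gb}
\int_\Omega\big(|\mathrm{Rm}'|^2-4|\Ric'|^2+R'^2\big)=c(n)\int_\Sigma\mathrm D(A',A',A,I,\dots,I),
\end{equation}
where $\mathrm D$ is the mixed discriminant and $c(n)>0$.

To see this, vary the Euclidean orthonormal frame so that vectors tangent to $\Sigma$ stay fixed. The variations of the connection and curvature forms satisfy $F'=d\omega'$. The integrand on the left of (\ref{gb}) is a nonzero multiple of
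\[\varepsilon_{i_1\dots i_n}F'^{i_1i_2}\wedge F'^{i_3i_4}\wedge dx^{i_5}\wedge\dots\wedge dx^{i_n},\]
which is exact. On $\Sigma$, in an adapted frame, $\omega'^{ac}=0$ and $\omega'^{an}=\pm A'^a$. Also $F'^{ac}=\mp(A'^a\wedge A^c+A^a\wedge A'^c)$ by the Gauss equation. Stokes' theorem gives (\ref{gb}) for some dimensional constant. For balls of constant curvature $t$ with unit round boundary, $A'=-\frac12I$ and the left integrand is $n(n-1)(n-2)(n-3)$. Hence $c(n)>0$.

Now $\mathrm D(I,A',A,I,\dots,I)$ is a multiple of $\langle\pi,A'\rangle=0$. Alexandrov's inequality for mixed discriminants \cite[\S5.5]{schn} then says that $\mathrm D(A',A',A,I,\dots,I)\leq0$, with equality only if $A'=0$. By (\ref{gb}), $\mathrm{Rm}'=0$ and $A'=0$. So $b=\mathcal L_X\delta$, where $X$ preserves both fundamental forms of $\Sigma$. After subtracting a Killing field, $X=0$ on $\Sigma$. Since $\Delta X=W'=0$, we get $b=0$.

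Finally, (\ref{dLambda}) is the first variation of $\frac12\int_\Omega R+\int_\Sigma H$ at a Ricci-flat metric.
\end{proof}

\section{Coordinates controlled by the mass}

We use the unnormalized mass
\[\m(g)=\lim_{\rho\to\infty}\int_{|x|=\rho}(\partial_jg_{ij}-\partial_ig_{jj})\nu^i,\]
and put $c_n=4(n-1)/(n-2)$. The symbol $O_\infty$ means that every derivative decays by one more power. The next proposition follows the method of \cite{wz}. We include a proof because the linear dependence on $\m$ is essential.

\begin{pro}\label{coord}
Let $(N,g)$ be complete, orientable and scalar-flat, and spin if $n\geq8$. Suppose it has one end, on which $g=(1+\mu|x|^{2-n})\delta+O_\infty(|x|^{1-n})$. Then there are a smooth map $f:N\to\R^n$ and a Lipschitz function $v:N\to[0,1]$ such that
\[f=x+O_\infty(|x|^{3-n}),\qquad v=O(|x|^{5/2-n}),\qquad\tfrac23g\leq f^*\delta\leq\tfrac32g\ \text{ on }\{v<1\},\]
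and
\[\int_N|\nabla v|^2+\int_{\{v<1\}}|\nabla^2f|^2\leq C(n)\,\m(g).\]
\end{pro}

\begin{proof}
The mass is a positive multiple of $\mu$, so $\mu\geq0$. Fix $i$ and a small number $t=t(n)>0$. We first construct a minimal graph in $N\times\R$ asymptotic to $tx^i$.

Put $\psi=8t\rho_0(|x|/\rho_0)^{3-n}$, so that $\Delta_\delta\psi=-(n-3)\psi/|x|^2$. If $t$ is small and then $\rho_0$ is large, $tx^i+\psi$ is a supersolution of the minimal surface equation on $|x|\geq\rho_0$. It is at least $7t\rho_0$ on $|x|=\rho_0$ and at most $6t\rho_0$ on $|x|=2\rho_0$. We get a global supersolution by taking the constant $\frac{13}2t\rho_0$ inside $|x|=\rho_0$, the smaller of the two functions between the spheres, and $tx^i+\psi$ outside. A subsolution is built in the same way.

Large coordinate spheres are mean convex, so the Dirichlet problem with boundary value $tx^i$ is solvable inside them. By the barriers and the interior gradient estimate \cite{sp}, a sequence of solutions converges to an entire solution $F$. Rescaled gradient and Schauder estimates give $F-tx^i=O_\infty(|x|^{3-n})$.

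Let $L$ be the Laplacian of the flat metric $\delta+t^2(dx^i)^2$. The equation gives $L(F-tx^i)=\mu\Phi+O_\infty(|x|^{-n})$, where $\Phi$ is a universal function, homogeneous of degree $1-n$. Since $n\geq4$, the Newtonian potential $\eta=L^{-1}\Phi$ exists and is homogeneous of degree $3-n$. The maximum principle gives
\begin{equation}\label{expand}
F=tx^i+\mu\eta+O_\infty(|x|^{5/2-n}).
\end{equation}

Let $\tilde g=g+dF^2$, let $A$ be the second fundamental form of the graph, and put $W=(1+|dF|_g^2)^{1/2}$. The Gauss equation and the Jacobi equation for $1/W$ give the identity of Schoen and Yau \cite{sy2},
\[\tilde R=|A|^2+2|\tilde\nabla\log W|^2-2\tilde\Delta\log W .\]
Hence $\int(c_n|\tilde\nabla\phi|^2+\tilde R\phi^2)\geq(c_n-2)\int|\tilde\nabla\phi|^2$ for compactly supported $\phi$. There is therefore a positive solution $w_i=1+O_\infty(|x|^{5/2-n})$ of $c_n\tilde\Delta w_i=\tilde Rw_i$. The scalar-flat metric $w_i^{4/(n-2)}\tilde g$ has nonnegative mass. Integrating $c_n\dv(w_i\tilde\nabla w_i)$ over large regions, we obtain
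\[\int_N\big((c_n-2)|\tilde\nabla w_i|^2+|A|^2w_i^2\big)d\tilde v\leq\m(\tilde g)+2\lim_{\rho\to\infty}\int_{S_\rho}\partial_\nu\log W .\]
The fluxes on the right are taken over round spheres of $\delta+t^2(dx^i)^2$. By (\ref{expand}), each is a universal multiple of $\mu$.

Put $f^i=F/t$ and $G^{ij}=\langle df^i,df^j\rangle$. For a large constant $C=C(n)$, define
\[v=\min\Big\{1,\ C|G-I|+C\sum_i|w_i-1|\Big\}.\]
On $\{v<1\}$ all $n$ graph metrics are comparable to $g$, each $w_i\geq\frac12$, and $|\nabla G|\leq C|\nabla^2f|$. There $|\nabla^2f^i|$ is comparable to $|A|$ for the $i$-th graph. The estimate follows.
\end{proof}

\section{Proof of the comparison theorem}

In this section, the constants in $\lesssim$ and $O(\cdot)$ depend only on $\Omega$, except in statements about decay at infinity.

\subsection{An asymptotically flat extension}

Let $r$ be the Euclidean distance to $\Omega$, with level sets $\Sigma_r$. Put
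\[N_+=\R^n\setminus\Omega,\qquad D=N_+\cap\{r\leq3\},\qquad B_j=\{r\leq j\}\subset\R^n .\]
Extend $g_0$ smoothly across $\Sigma$. Pull it back by a diffeomorphism close to the identity which fixes $\Sigma$ and, near $\Sigma$, matches the normal geodesics of $\delta$ with those of $g_0$. After cutting off in $r$, we have a smooth metric $g_0=\delta+h$ on $\R^n$ such that
\[g_0=dr^2+\gamma_r\text{ on }N_+,\qquad\operatorname{supp}h\subset B_1,\qquad\|h\|_{C^4}\leq\ep:=C\ep_0 .\]
Write $\Ric_0$, $R_0$, $\Gamma$, $dv_0$ for its curvatures, Christoffel symbols and volume form, and put $\Ric_{rr}=\Ric_0(\partial_r,\partial_r)$. Let $\beta=r^2(3-r)^2$ on $D$ and $\beta=0$ elsewhere. Since $\Ric_0=0$ on $\Omega$, we have $|\Ric_0|\lesssim\ep\beta$.

Let $A_0$ and $H_0$ refer to $\Sigma_r$ in $g_0$, and put $\Pi=H_0^2-|A_0|^2>0$. Following Bartnik \cite{ba} and Shi and Tam \cite{st}, consider $g=u^2dr^2+\gamma_r$ on $N_+$. Its scalar curvature is $R_0$, and the mean curvature of $\Sigma$ is $H_Y$, if
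\begin{equation}\label{qs}
2H_0\partial_ru=2u^2\Delta_{\gamma_r}u+(\Pi-2\Ric_{rr})(u-u^3),\qquad u|_{r=0}=H_0/H_Y .
\end{equation}
For small $\ep$ the coefficient $\Pi-2\Ric_{rr}$ is positive. By the maximum principle the solution stays between two positive constants, so it exists for all $r$. Comparison with $(1-e^{-cr})^{-1/2}$ on $r\leq1$, and with a constant afterwards, gives the uniform bound
\begin{equation}\label{ubound}u\lesssim1+r^{-1/2}.\end{equation}
We have no uniform lower bound for $u$.

For $r\geq1$, \cite[Theorem 2.1]{st} applies. It gives $u=1+m_0|x|^{2-n}+O(|x|^{1-n})$ and $\m(g)=2\lim\int_{\Sigma_r}H_0(1-u^{-1})$. Schauder estimates upgrade the error to $O_\infty$. After a radial change of coordinates of size $O(|x|^{3-n})$, the end has the form required in Proposition \ref{coord}. Set
\[s=\frac{(u-1)^2}u,\qquad S=\int_{N_+}\Pi s\,dv_0,\qquad\mathfrak b=\int_\Sigma(H_0-H_Y)\,dv_\sigma .\]
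Equation (\ref{qs}) gives
\[\frac d{dr}\int_{\Sigma_r}H_0(1-u^{-1})=\int_{\Sigma_r}\Big((u-1)\Ric_{rr}-\frac12\Pi s\Big),\]
and hence
\begin{equation}\label{mass}
\m(g)=2\mathfrak b-S+2\int_D(u-1)\Ric_{rr}\,dv_0 .
\end{equation}

Glue $M$ to $N_+$ to obtain a manifold $N$ with a Lipschitz metric $g$. Its distributional scalar curvature has the singular part $2(H-H_Y)=2\langle Y,\nu\rangle$ on $\Sigma$. By hypothesis,
\[\int_M(2|\nabla\phi|^2+R_g\phi^2)+2\int_\Sigma\langle Y,\nu\rangle\phi^2\geq2\int_M|\nabla\phi+\phi Y|^2\geq0 .\]
In a thin strip inside $M$, interpolate between $g$ and a smooth continuation of the exterior metric. As the strip shrinks, these smooth metrics converge uniformly, with bounded first derivatives. In coordinates,
\begin{equation}\label{divform}
\mathcal R(g):=R_g\sqrt{\det g}=\partial_i\mathcal W^i(g,\partial g)+\mathcal L(g,\partial g),
\end{equation}
with $\mathcal W$ linear and $\mathcal L$ quadratic in $\partial g$. So smoothing changes $\int R_g\phi^2$ by at most a fixed multiple of the integral of $\phi^2+|\phi||\nabla\phi|$ over the strip. By the Sobolev inequality on $N$, for each $\kappa>0$ we obtain a smooth metric, still called $g$ and unchanged on $N_+$, such that
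\begin{equation}\label{form}
\int_N(2|\nabla\phi|^2+R_g\phi^2)dv\geq\int_DR_0\phi^2dv-\kappa\Big(\int_N|\nabla\phi|^2dv+c^2\Big)
\end{equation}
whenever $\phi-c$ has compact support and $c\in\R$. Below, $\nabla$ and $dv$ refer to this metric. On $N_+$ we have $dv=u\,dv_0$.

We will often use the identities
\begin{equation}\label{swap}
u+u^{-1}=2+s,\qquad|u-1|=\sqrt{su},\qquad|1-u^{-1}|=\sqrt{s/u},
\end{equation}
together with $\int_Ds\,dv_0\lesssim S$. In particular, for a uniformly bounded function $F\geq0$,
\[\int_DF(u+u^{-1})dv_0\lesssim\int_DF\,dv_0+S .\]
By (\ref{ubound}), $\int_0^\infty u(1+r)^{1-n}dr\lesssim1$ on each normal line. The Cauchy-Schwarz inequality along these lines gives, for $\psi$ tending to zero at infinity,
\begin{equation}\label{hardy1}
\int_D\psi^2(1+u)dv_0\lesssim\int_N|\nabla\psi|^2dv .
\end{equation}

\subsection{Charts and their defect}

Let $x:N_+\to\R^n$ be the inclusion. A {\em chart} is a smooth map $f:N\to\R^n$ together with a Lipschitz function $v:N\to[0,1]$ such that
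\begin{itemize}
\item $f$ differs from a Euclidean motion of $x$ by $O_\infty(|x|^{3-n})$;
\item $v=O(|x|^{5/2-n})$ and $\nabla v\in L^2$;
\item $\frac12g\leq f^*\delta\leq2g$ on $\{v<1\}$.
\end{itemize}
The map need not be injective on $\{v<1\}$. Charts exist, since we may take $v=1$ on a large compact set. Put $\zeta=1-v$ and $k=g-f^*g_0$. Let $\nabla df$ be the Hessian of $f$ as a map into $(\R^n,g_0)$. On $\{v<1\}$ we have $|k|\lesssim1$ and $|\nabla k|\lesssim|\nabla df|$.

On $D$, the map $J=I+(u-1)\partial_r\otimes dr$ is a bundle isometry from $g$ to $g_0$. Regard $\Theta=df\circ J^{-1}$ as a matrix in Euclidean coordinates, and put
\[\Xi=|\Theta-I|+\min\{|f-x|,1\}.\]
Both are uniformly bounded on $\{v<1\}$. The {\em defect} of the chart is $\D=\D_1+\D_2+S$, where
\[\D_1=\int_N(|\nabla v|^2+\zeta^2|\nabla df|^2)dv,\qquad\D_2=\int_D\zeta^2\Xi^2dv_0 .\]

Vector fields on $\R^n$ pull back to $\{v<1\}$, and the divergence theorem applies there in the metric $f^*\delta$. Use the field $y/(1+|y|^2)$, whose divergence is at least $(n-2)/(1+|y|^2)$. If $\psi=O(|x|^{5/2-n})$ is Lipschitz and vanishes on $\{v=1\}$, we get
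\begin{equation}\label{hardy2}
\int_N\frac{\psi^2}{1+|f|^2}dv\lesssim\int_N|\nabla\psi|^2dv .
\end{equation}
Apply (\ref{hardy1}) to $v$ and $\zeta|k|$, and (\ref{hardy2}) to $\zeta v$ and $\zeta|k|$. This gives
\begin{equation}\label{small}
\int_D(v^2+\zeta^2|k|^2)(1+u)dv_0+\int_N\frac{\zeta^2(v^2+|k|^2)}{1+|f|^2}dv\lesssim\D_1 .
\end{equation}

\begin{lem}\label{anchor}
For small $\ep$, the map of any chart can be composed with a Euclidean motion so that the resulting chart satisfies $\D_2\lesssim\D_1+S$.
\end{lem}

\begin{proof}
Put $\Phi=\zeta\Theta$. Take averages on $D=\Sigma\times[0,3]$ with respect to $dv_\sigma dr$. Choose the orthogonal part of the motion so that the average $\Phi_0$ of $\Phi$ is symmetric and nonnegative. Then choose the translation so that each $f^i-x^i$ has median zero on $D$. Put $e=\D_1+S+\ep^2\D_2$. It suffices to prove $\D_2\lesssim e$.

The difference $B=J\nabla J^{-1}-\nabla^{g_0}$ is a one-form with values in skew endomorphisms. It has no tangential-tangential part, and
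\[B(X)\partial_r=(u^{-1}-1)A_0X\quad(X\text{ tangent to }\Sigma_r),\qquad B(\partial_r)\partial_r=-\nabla^{\gamma_r}u .\]
By the definition of $\nabla df$, for every $X$,
\[X(\Theta)=\Theta B(X)+\nabla df(X,J^{-1}\cdot)+\Theta\,\Gamma_x(X)-\Gamma_f(\Theta JX)\Theta .\]
Write $G=|\nabla v|+\zeta|\nabla df|$, and let $d_\Sigma$ be the derivative along $\Sigma_r$. Then
\[\begin{split}|d_\Sigma\Phi|&\lesssim G+|1-u^{-1}|+\ep\zeta\Xi,\\
|\partial_r\Phi-\Phi B(\partial_r)|&\lesssim uG+|u-1|+\ep\zeta\Xi .\end{split}\]
By (\ref{swap}), $\int_Du|d_\Sigma\Phi|^2dv_0\lesssim e$.

If $\psi\geq0$ vanishes on half of $\Sigma_r$, or on half of $D$, the $W^{1,1}$ Poincar\'e inequality for $\psi^2$ gives
\begin{equation}\label{poin}\int\psi^2\lesssim\int\psi|d\psi|\end{equation}
on that set. Apply this on $\Sigma_r$ to the positive and negative parts of each entry of $\Phi$ minus its median. For a small fixed $\alpha$ we have
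\[\psi|d_\Sigma\psi|\leq\alpha\psi^2(2+s)+\alpha^{-1}u|d_\Sigma\psi|^2,\]
and $\psi$ is bounded. So, if $\bar\Phi(r)$ is the average on $\Sigma_r$,
\[\int_D|\Phi-\bar\Phi(r)|^2dv_0\lesssim e .\]
The term $B(\partial_r)$ is linear in $d_\Sigma(u-1)$. Integrating it by parts on $\Sigma_r$, and using $\int_Du\,dv_0\lesssim1$, we find
\[\int_0^3|\bar\Phi'|dr\lesssim\int_D\big(uG+|u-1|+\ep\zeta\Xi+|u-1||d_\Sigma\Phi|\big)dv_0\lesssim\sqrt e+e .\]
As $\bar\Phi$ is bounded, its oscillation is $O(\sqrt e)$. Thus $\int_D|\Phi-\Phi_0|^2dv_0\lesssim e$.

Under the identification $J$,
\begin{equation}\label{kframe}k=g_0(x)-\Theta^Tg_0(f)\Theta .\end{equation}
Hence $\operatorname{dist}(\Phi,O(n))\lesssim v+\zeta|k|+\ep\zeta\Xi$. By (\ref{small}) and the choice of $\Phi_0$, we get $|\Phi_0-I|^2=\operatorname{dist}(\Phi_0,O(n))^2\lesssim e$. It follows that $\int_D\zeta^2|\Theta-I|^2dv_0\lesssim e$.

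Finally, apply (\ref{poin}) on $D$ to $\psi=\zeta\min\{(f^i-x^i)_\pm,1\}$. Here
\[|d\psi|_{g_0}\lesssim(1+u)|\nabla v|+\zeta|\Theta-I|+|u-1| .\]
So $\psi|d\psi|\lesssim\alpha\psi^2(1+s)+\alpha^{-1}(u|\nabla v|^2+\zeta^2|\Theta-I|^2+s)$. This gives $\int_D\psi^2dv_0\lesssim e$.
\end{proof}

Fix a smooth function with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,1]$. Let $\chi$ be its composition with $v$. Define
\[\varrho=R_0(x)1_D+\chi\big(\langle f^*\Ric_0,k\rangle-R_0(f)\big).\]
This will be the linear part of the scalar curvature after the subtraction. Part (b) of the next lemma shows that its integral matches the last term of (\ref{mass}).

\begin{lem}\label{linear}
Every chart satisfies the following.

(a) $\int_{N\setminus D}\zeta^2\beta(f)\,dv\lesssim\D$.

(b) $\int_N\varrho\,dv=2\int_D(u-1)\Ric_{rr}\,dv_0+O(\ep\D)$ and $\int_N\varrho^2dv\lesssim\ep^2\D$.

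(c) If $\psi$ is Lipschitz and $0\leq\psi\lesssim\zeta$, then
\[\int_{f^{-1}(B_2)}\psi^2dv\lesssim\int_{f^{-1}(B_2)}|\nabla\psi|^2dv+\int_D\psi^2dv_0+\D .\]
\end{lem}

\begin{proof}
Let $\tilde\chi$ be either $\chi$ or $(1-v^2)^2$. In both cases
\[\tilde\chi\leq4\zeta^2,\qquad1-\tilde\chi\lesssim v^2,\qquad|\nabla\tilde\chi|\lesssim v\zeta|\nabla v| .\]
Put $Z_0=\Xi^2+|u-1|\Xi$. We have $|u-1|\Xi\leq s+u\Xi^2$ and $|d\tilde\chi|_{g_0}\lesssim u|\nabla v|^2+(4+s)v^2$. Hence, by (\ref{swap}) and (\ref{small}),
\begin{equation}\label{errors}
\int_D\big(\tilde\chi Z_0+(1-\tilde\chi)(1+u)+|d\tilde\chi|_{g_0}\big)dv_0\lesssim\D .
\end{equation}
Let $\xi=T(f-x)$, where $T$ is a fixed compactly supported smooth map equal to the identity on the unit ball. On $D\cap\{v<1\}$,
\begin{equation}\label{taylor}\begin{split}
d\xi&=\Theta-I+(u-1)\partial_r\otimes dr+O(Z_0),\\
F(f)&=F(x)+dF(\xi)+O(\|F\|_{C^{1,1}}\Xi^2)
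\end{split}\end{equation}
for any function $F$ on $\R^n$. These also hold where $|f-x|>1$, because $\Xi\geq1$ there.

(a) Take $\tilde\chi=(1-v^2)^2\geq\zeta^2$. Since $|\det df|=u|\det\Theta|$, (\ref{taylor}) gives
\[\beta(f)|\det df|=\beta+\dv_\delta(\beta\xi)+O(Z_0).\]
The field $\beta\xi$ is bounded and vanishes on $\partial D$. By (\ref{errors}),
\[\int_D\tilde\chi\beta(f)\,dv_{f^*\delta}=\int_{\R^n}\beta+O(\D).\]
On the other hand, $\beta$ is the divergence of $\nabla\Delta^{-1}\beta$, which is $O((1+|y|)^{1-n})$. The divergence theorem on $N$ and (\ref{small}) give
\[\int_N\tilde\chi\beta(f)\,dv_{f^*\delta}=\int_{\R^n}\beta+O\Big(\int_N\frac{v\zeta|\nabla v|}{1+|f|}dv\Big)=\int_{\R^n}\beta+O(\D).\]
Subtract the two identities.

(b) Off $D$ we have $|\varrho|\lesssim\ep\zeta^2\beta(f)$, which is handled by (a). On $D$, write $\varrho=(1-\chi)R_0+\chi\varrho_1$. By (\ref{kframe}), $k=O(\Xi)$ and $\varrho_1=O(\ep\Xi)$. This gives the bound on $\int\varrho^2$, and also $u\varrho_1=\varrho_1+O(\ep Z_0)$. By (\ref{kframe}) and (\ref{taylor}),
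\[k=-\mathcal L_\xi g_0+2(u-1)dr^2+O(Z_0).\]
Using the contracted Bianchi identity,
\[\begin{split}\varrho_1&=\langle\Ric_0,k\rangle-dR_0(\xi)+O(\ep\Xi^2)\\
&=2(u-1)\Ric_{rr}-2\dv_{g_0}(\Ric_0(\xi))+O(\ep Z_0).\end{split}\]
The field $\Ric_0(\xi)$ is $O(\ep)$ and vanishes on $\partial D$. Integrate against $\chi\,dv_0$ and use (\ref{errors}).

(c) Apply the divergence theorem to $\psi^2$ times a field that equals $y$ on $B_1$ and is supported in $B_2$. Since $\beta\geq1$ on $B_2\setminus B_1$,
\[\int_{f^{-1}(B_2)}\psi^2dv\lesssim\int_{f^{-1}(B_2)}|\nabla\psi|^2dv+\int_N\psi^2\beta(f)dv .\]
Estimate the last term by (\ref{swap}) on $D$ and by (a) off $D$.
\end{proof}

\subsection{Subtracting the reference}

Let $(f,v)$ be a chart. We first shrink $\{v<1\}$, so that the errors can be absorbed by a Dirichlet integral.

Choose a smooth compact region between $\{v\geq\frac12\}$ and $\{v>\frac14\}$. Its capacity is at most $16\D_1$. Compose twice its capacitary potential with a smooth concave function which is the identity on $[0,1]$ and is constant on $[\frac32,\infty)$. The result $U_1$ is smooth and superharmonic, and $U_1\geq1$ on $\{v\geq\frac12\}$.

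Next, multiply $|\nabla df|^2$ by a smooth cutoff which is compactly supported in $\{v<\frac34\}$ and equals $1$ on $\{v\leq\frac12\}\cap f^{-1}(B_1)$. Let $U_2$ be the decaying solution of Poisson's equation with this source. Then $U=U_1+U_2$ satisfies
\[\int_{\{U<1\}}|\nabla U|^2\leq\int_N(-\Delta U)\lesssim\D .\]

Replace $v$ by $\min\{U,1\}$. The new $\zeta$ is at most twice the old one, so the defect grows by at most a bounded factor. We keep the notation $v,\zeta,\chi,\varrho$ for the new chart; $\chi$ is now smooth. Testing $-\Delta U$ against $\zeta^2\psi^2$ gives
\[\int_{f^{-1}(B_1)}\zeta^2|\nabla df|^2\psi^2+\int_N\zeta|\nabla v|^2\psi^2\leq\int_N|\nabla\psi|^2\]
for compactly supported $\psi$. Put
\[K=\{v\leq\tfrac12\}\cap f^{-1}(B_1),\qquad Z=(|\nabla df|^2+|\nabla v|^2+|k|^2+v^2)1_K .\]
Combine the last inequality with (\ref{small}), (\ref{hardy1}), and (\ref{hardy2}) applied to $\zeta^2\psi$. We obtain
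\begin{equation}\label{Z}
\int_NZ\,dv\lesssim\D,\qquad\int_N(Z+1_K+1_D)\psi^2dv\lesssim\int_N|\nabla\psi|^2dv .
\end{equation}

Now define
\[g'=g-\chi f^*h .\]
This smooth metric equals $g$ outside the compact set $K$, and $|g'-g|\lesssim\ep$.

\begin{lem}\label{subtract}
If $\ep$ and $\kappa$ are small and $\phi-c$ has compact support, then
\[\begin{split}\int_N(c_n|d\phi|_{g'}^2+R_{g'}\phi^2)dv_{g'}\geq{}&\int_N|\nabla\phi|^2dv\\
&+c^2\Big(2\int_D(u-1)\Ric_{rr}\,dv_0-C\ep\D-\kappa\Big).\end{split}\]
\end{lem}

\begin{proof}
Use $f$ as local coordinates on $\{v<1\}$. Then $g=g_0+k$ and $g'=\delta+k+(1-\chi)h$. On $K$ we have $|k|+|\partial k|+|\partial\chi|\lesssim\sqrt Z$.

The Euler-Lagrange expression of $\mathcal L$ in (\ref{divform}) is $-\sqrt{\det b}\,G_b$, where $G_b$ is the Einstein tensor of the metric $b$. So Taylor's formula gives
\begin{equation}\label{second}
\mathcal R(b+k)=\mathcal R(b)-\sqrt{\det b}\,\langle G_b,k\rangle_b+\partial_iV^i(b;k)+Q(b;k).
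\end{equation}
Here $V$ and $Q$ are smooth functions of $(b,\partial b,k)$, and polynomials in $\partial k$ of degree one and two. They vanish to first and second order respectively at $(k,\partial k)=0$.

Expand $\mathcal R(g')$ about $\delta$. Write $\mathcal R(g)$ as $1-\chi$ times its expansion about $\delta$ plus $\chi$ times its expansion about $g_0$. This gives
\[\mathcal R(g')-\mathcal R(g)=-\chi\big(\mathcal R(g_0)-\sqrt{\det g_0}\,\langle G_{g_0},k\rangle_{g_0}\big)+\partial_iV^i_*+Q_*,\]
where
\[\begin{split}
V_*={}&V(\delta;k+(1-\chi)h)-(1-\chi)V(\delta;k+h)-\chi V(g_0;k),\\
Q_*={}&Q(\delta;k+(1-\chi)h)-(1-\chi)Q(\delta;k+h)-\chi Q(g_0;k)\\
&+\big(V(g_0;k)-V(\delta;k+h)\big)\cdot\partial\chi .
\end{split}\]
Both vanish outside $K$, so they define a smooth vector density and a smooth density on $N$. We claim that
\[|V_*|\lesssim\ep\sqrt Z,\qquad|Q_*|\lesssim\ep Z .\]
Where $v\leq\frac14$, they equal $V(\delta;k)-V(g_0;k)$ and $Q(\delta;k)-Q(g_0;k)$, and the claim follows from the orders of vanishing. On the rest of $K$ we have $Z\geq\frac1{16}$, and the claim follows because $V_*$ and $Q_*$ vanish when $h=\partial h=0$.

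Also,
\[\mathcal R(g_0)-\sqrt{\det g_0}\,\langle G_{g_0},k\rangle_{g_0}=\sqrt{\det g}\,\big(R_0-\langle\Ric_0,k\rangle\big)+O(\ep|k|^2).\]
Multiply by $\phi^2$, integrate the divergence by parts, and use (\ref{form}). The left side of the lemma is at least
\[(c_n-2-C\ep-\kappa)\int_N|\nabla\phi|^2dv+\int_N\varrho\phi^2dv-C\ep\int_NZ\phi^2dv-\kappa c^2 .\]
Write $\phi=c+\psi$. By (\ref{Z}), $\int Z\phi^2\lesssim c^2\D+\int|\nabla\psi|^2$. The function $\varrho$ is $O(\ep)$ and is supported in $K\cup D$. So (\ref{Z}) and Lemma \ref{linear}(b) give
\[\Big|\int_N\varrho(\phi^2-c^2)dv\Big|\lesssim\ep\Big(c^2\D+\int_N|\nabla\psi|^2dv\Big).\]
Since $c_n-2>2$, the result follows from the formula for $\int\varrho$ in Lemma \ref{linear}(b).
\end{proof}

\subsection{Improving the chart}

\begin{pro}\label{contract}
There is $C_1=C_1(\Omega)>0$ such that, for small $\ep$ and $\kappa$, every chart of defect $\D$ gives rise to a chart of defect
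\[\D'\leq C_1(2\mathfrak b+\kappa)+\tfrac12\D .\]
\end{pro}

\begin{proof}
Lemma \ref{subtract} with $c=0$ shows that the conformal Laplacian of $g'$ is coercive. Hence there is $w>0$, with $w=1+A|x|^{2-n}+O_\infty(|x|^{1-n})$, such that $g''=w^{4/(n-2)}g'$ is scalar-flat. Its mass is
\[\m(g'')=\m(g)-\int_N(c_n|dw|_{g'}^2+R_{g'}w^2)dv_{g'} .\]
By approximation, Lemma \ref{subtract} applies to $\phi=w$ with $c=1$. The terms containing $\Ric_{rr}$ cancel against (\ref{mass}), and we get
\begin{equation}\label{key}
\mathcal E:=\m(g'')+\int_N|\nabla w|^2dv+S\leq2\mathfrak b+\kappa+C\ep\D .
\end{equation}
All three terms of $\mathcal E$ are nonnegative.

Apply Proposition \ref{coord} to $g''$, obtaining $f'$ and $v''$. Put $v'=\min\{1,v''+C|w-1|\}$ for a large dimensional constant $C$. Then $(f',v')$ is a chart for $g$. If $\nabla'^2$ denotes the $g'$-Hessian of the components of a map, then
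\begin{equation}\label{flat}
\int_N|\nabla v'|^2dv+\int_{\{v'<1\}}|\nabla'^2f'|^2dv\lesssim\mathcal E .
\end{equation}
Compose $f'$ with the motion from Lemma \ref{anchor}. This preserves (\ref{flat}) and gives $\D'\lesssim\D_1'+S$. It remains to bound $\nabla df'$.

Let $\Gamma[f]=(df)^{-1}\Gamma_f(df,df)$, and let $\Psi$ be the difference tensor $\nabla^g-\nabla^{g'}$. Then
\[\nabla df'=\nabla'^2f'+df'(\Gamma[f']-\Psi),\]
and likewise for $f$. In the coordinates $f$, the tensor $\Psi$ is the difference of the Christoffel symbols of $g_0+k$ and $g_0+k-\chi h$. The two cases in the proof of Lemma \ref{subtract} give
\[|\Psi-\chi\Gamma[f]|\lesssim\ep\sqrt Z .\]
In particular $\int\chi^2|\nabla'^2f|^2dv\lesssim\D$. With $\zeta'=1-v'$, put
\[\psi_1=\chi\zeta'|df-df'|_{g'},\qquad\psi_2=\chi\zeta'\min\{|f-f'|,1\}.\]
Since $\Gamma$ is supported in $B_1$ and is $O(\ep)$ in $C^1$,
\begin{equation}\label{hess}\begin{split}
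\zeta'|\nabla df'|\lesssim{}&\zeta'|\nabla'^2f'|+\ep\sqrt Z+\ep\zeta'(1-\chi)1_{\{f'\in B_1\}}\\
&+\ep(\psi_1+\psi_2)\big(1_{\{f\in B_1\}}+1_{\{f'\in B_1\}}\big).
\end{split}\end{equation}

By (\ref{hardy2}) for $f'$, the integral of $\zeta'^2(1-\chi)^2$ over $\{f'\in B_1\}$ is $O(\D+\mathcal E)$. Next,
\[\begin{split}|\nabla\psi_1|&\lesssim|\nabla v|+|\nabla v'|+\chi|\nabla'^2f|+\zeta'|\nabla'^2f'|,\\
|\nabla\psi_2|&\lesssim|\nabla v|+|\nabla v'|+\psi_1 ,\end{split}\]
and $\psi_1+\psi_2\lesssim\zeta\Xi+\zeta'\Xi'$ on $D$. Apply Lemma \ref{linear}(c) with each of the two charts, first to $\psi_1$ and then to $\psi_2$. The integral of $\psi_1^2+\psi_2^2$ over $\{f\in B_2\}\cup\{f'\in B_2\}$ is $O(\D+\D'+\mathcal E)$.

Integrating the square of (\ref{hess}) now gives $\D'\lesssim\mathcal E+\ep^2(\D+\D')$. For small $\ep$, it follows that $\D'\leq C_1\mathcal E+C\ep^2\D$. Insert (\ref{key}) and decrease $\ep$ once more.
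\end{proof}

Taking the infimum over all charts, we obtain
\begin{equation}\label{final}0\leq\inf\D\leq2C_1(2\mathfrak b+\kappa).\end{equation}
Letting $\kappa\to0$ gives $\mathfrak b\geq0$, which is the inequality of Theorem \ref{main}.

\subsection{The case of equality}

Suppose $\mathfrak b=0$. By (\ref{final}), there are smoothings with $\kappa_j\to0$ and charts $(f_j,v_j)$ whose defects tend to zero. Then $S=0$, so $u\equiv1$. The smoothed metrics converge uniformly, and on each compact subset of the interior of $M$ they eventually equal the original metric. By (\ref{small}) and the Poincar\'e inequality on the fixed manifold $M\cup D$, both $v_j$ and $\zeta_j|k_j|$ tend to zero in $H^1(M\cup D)$.

Let $T$ be the radial retraction of $\R^n$ onto a ball of large radius $L$, and put $F_j=\zeta_jT(f_j)$. Then $|dF_j|\leq L|\nabla v_j|+C$. A subsequence converges weakly in $H^1$ and almost everywhere to a map $F$ with $|dF|\leq C$ and $F=x$ on $D$. As $C$ is independent of $L$, we have $|F|<L$ when $L$ is large. So $f_j\to F$ almost everywhere, after passing to a further subsequence.

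On compact subsets of the interior of $M$, the forms $\zeta_jdf_j$ are bounded in $H^1$, and they converge in $L^2$ to $dF$. Passing to the limit gives $F^*g_0=g$ and $\nabla dF=0$. Thus $F$ is a smooth local isometry on the interior of $M$.

In particular $F$ is open there, and it is the identity on $\Sigma$. The boundary of the compact set $F(M)$ therefore lies in $\Sigma$. So $F(M)=\bar\Omega$, and $F$ maps the interior of $M$ properly onto $\Omega$. This is a covering of a simply connected domain, hence an isometry. The proof of Theorem \ref{main} is complete.

\section{Positivity and the limit at spatial infinity}

We return to the energy (\ref{qle}), which is now defined whenever $\sigma+d\tau^2\in\mathcal U$. The reference surface is the graph of $\tau$ over the boundary of a Ricci-flat ball, in the vacuum spacetime $-dt^2+g_0$. If $\sigma+d\tau^2$ embeds in $\R^n$ as a strictly convex hypersurface, Corollary \ref{by} shows that the ball is flat, and (\ref{qle}) is the usual Wang-Yau energy.

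Suppose $\Sigma=\partial M$, with $M$ as in the definition of a fill-in. Following \cite[Definition 5.1]{wy2}, call $\tau$ {\em admissible} if three conditions hold:
\begin{enumerate}
\item $\sigma+d\tau^2\in\mathcal U$.
\item Jang's equation $\tr_{g+dF^2}\big(\nabla^2F/\sqrt{1+|dF|^2}-p\big)=0$ has a smooth solution on $M$ with $F|_\Sigma=\tau$.
\item $\mathcal H_\theta>0$ for $\sinh\theta=-\nu(F)/\sqrt{1+|\nabla\tau|^2}$.
\end{enumerate}
The last condition is automatic when $\tau$ is constant.

\begin{cor}
If $(M,g,p)$ satisfies the dominant energy condition and $\tau$ is admissible, then $E(\Sigma,\tau)\geq0$.
\end{cor}

\begin{proof}
The metric $\tilde g=g+dF^2$ is a fill-in of $\sigma+d\tau^2$. It carries a vector field $Y$ with
\[\tilde R\geq2|Y|^2-2\dv Y,\qquad\sqrt{1+|\nabla\tau|^2}\,(\tilde H-\langle Y,\tilde\nu\rangle)=\mathcal H_\theta .\]
These are the identities of \cite{sy2} and \cite[\S4]{wy2}; see \cite[Lemmas 2.2 and 2.3]{chow} for the computation in all dimensions. The volume form of $\sigma+d\tau^2$ is $\sqrt{1+|\nabla\tau|^2}\,dv_\sigma$. So Theorem \ref{main} gives $\int\mathcal H_\theta\,dv_\sigma\leq\Lambda(\sigma+d\tau^2)$.
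\end{proof}

Now consider an asymptotically flat end with $g=\delta+b$, where
\[\partial^jb=O(|x|^{-q-j})\ \ (j\leq9),\qquad p=O(|x|^{-q-1}),\qquad q>\frac{n-2}2 .\]
Assume that the ADM limits over the coordinate spheres $S_r$ exist:
\[E=\frac{\m(g)}{2(n-1)\omega_{n-1}},\qquad P_i=\lim_{r\to\infty}\frac1{(n-1)\omega_{n-1}}\int_{S_r}(p_{ij}-(\tr p)g_{ij})\nu^j .\]
The next theorem is the analogue of \cite[Theorem 3.1]{wy3} in higher dimensions.

\begin{thm}\label{limit}
Fix $a\in\R^n$ and put $\tau=-a\cdot x$. Then $E(S_r,\tau)$ is defined for all large $r$, and
\[\lim_{r\to\infty}E(S_r,\tau)=\sqrt{1+|a|^2}\,E+a\cdot P .\]
\end{thm}

\begin{proof}
Rescale $S_r$ to the unit sphere. The energy is divided by $r^{n-2}$, and the rescaled $b$ and $p$ are $O(r^{-q})$. When $b=0$, the metric $\hat\sigma=\sigma+d\tau^2$ is that of an ellipsoid. So $\hat\sigma\in\mathcal U$ for large $r$, and $\Lambda$ is smooth by Proposition \ref{exist}. After an integration by parts the minimization in (\ref{qle}) is pointwise, so that term is also a smooth function of the data. Quadratic errors contribute $O(r^{n-2-2q})\to0$. It suffices to expand to first order at the flat data.

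Put $\gamma=\sqrt{1+|a|^2}$ and $\ell=\sqrt{1+|\nabla\tau|^2}$. On the unit sphere, $\Delta\tau=-(n-1)\tau$ and $\ell^2=\gamma^2-\tau^2$. The minimizing angle satisfies
\[\ell\sinh\theta=-\tau,\qquad\ell\cosh\theta=\gamma,\qquad d\theta=-\gamma\ell^{-2}d\tau .\]
The ellipsoid has second fundamental form $\hat A=\gamma\ell^{-1}\sigma$, and
\[\ell\hat H=\gamma(n-1-\ell^{-2}|\nabla\tau|^2)=\mathcal H_\theta .\]
So the zeroth order term vanishes. Since $\hat\sigma^{-1}=\sigma^{-1}-\ell^{-2}\nabla\tau\otimes\nabla\tau$, formula (\ref{dLambda}) shows that the variation of $\Lambda$ is
\[\frac12\int\Big((\mathcal H_\theta-\gamma)\tr_\Sigma b-\frac{(n-3)\gamma}{\ell^2}b(\nabla\tau,\nabla\tau)\Big).\]
In varying the minimum we may hold $\theta$ fixed. By (\ref{gmc}), its variation is
\[\frac12\int\Big(\mathcal H_\theta\tr_\Sigma b-\frac{(n-3)\gamma}{\ell^2}b(\nabla\tau,\nabla\tau)\Big)+\int\big(\gamma H'-\tau\tr_\Sigma p+p(\nabla\tau,\nu)\big).\]
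Here $\tau=-a\cdot\nu$ and $\nabla\tau=-a^\top$. The difference of the two variations is therefore
\[-\frac\gamma2\int(2H'+\tr_\Sigma b)+\int\big(p(a,\nu)-(\tr p)\,a\cdot\nu\big).\]
Finally, $2H'+\tr_\Sigma b=(d\tr b-\dv b)(\nu)-\dv_\Sigma(b(\nu,\cdot)^\top)$. Scaling back gives the two ADM integrals.
\end{proof}

If $E>|P|$, the minimum of this limit over $a$ is the ADM mass $\sqrt{E^2-|P|^2}$.

\section{Explicit computation for Berger spheres}

We close with a family on which the reference term can be evaluated. Write the unit round metric of $S^3$ as $\frac14g_{S^2}+\omega^2$, where $\omega$ is the Hopf connection form. The Berger metrics are $\sigma_s=\frac14g_{S^2}+s^2\omega^2$.

\begin{pro}
For $s$ near $1$, every fill-in of $(S^3,\sigma_s)$ with $R\geq0$ and $H>0$ satisfies
\[\int_{S^3}H\,dv_{\sigma_s}\leq2\pi^2s(4-s).\]
Equality holds exactly for the Taub-NUT ball below.
\end{pro}

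\begin{proof}
The Taub-NUT metric
\[(1+\lambda\rho^2)\Big(d\rho^2+\frac{\rho^2}4g_{S^2}\Big)+\frac{\rho^2}{1+\lambda\rho^2}\,\omega^2\]
is smooth and Ricci-flat on the part of $\R^4$ where $1+\lambda\rho^2>0$. Take $\lambda=s^{-2}-s^{-1}$ and the ball $\rho^2\leq s$. Its boundary metric is $\sigma_s$. After a dilation of coordinates, it tends smoothly to the Euclidean unit ball as $s\to1$. The level sets of $\rho$ have volume $2\pi^2\rho^3(1+\lambda\rho^2)^{1/2}$. Differentiating along the unit normal at $\rho^2=s$ gives
\[\int H_0=2\pi^2\Big(3\rho^2+\frac{\lambda\rho^4}{1+\lambda\rho^2}\Big)=2\pi^2s(4-s).\]
Now apply Theorem \ref{main}.
\end{proof}

For $s\neq1$ this maximizer is not flat. By its uniqueness, $\sigma_s$ has no strictly convex isometric embedding into $\R^4$, so the bound is not a case of the theorem of Shi and Tam.

\end{document}
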